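# Ext-enhanced Koszul duality and mirror symmetry for finite Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite Coxeter group we prove that Ext groups between Soergel bimodules are free, describe them by logarithmic forms, and prove the Ext-enhanced monoidal Koszul duality proposed by Hogancamp and Makisumi. We deduce the mirror symmetry of y-ified triply graded homology in every finite type, and the row–column mirror symmetry of y-ified colored HOMFLY homology for every link.

## 1. Results

### Notation

We work over $k=\mathbb R$. Let $W$ be a finite Coxeter group acting by reflections on a Euclidean space $V$ of dimension $r$. We allow $V^W\ne0$. Let $R=k[x_1,\dots,x_r]$ and $S=k[y_1,\dots,y_r]$ be two copies of $k[V]$ in orthonormal coordinates, with generators of internal degree 2. On a bimodule, $x,y$ denote left actions and $x',y'$ denote right actions.

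For a simple reflection $s$, put $B_s=R\otimes_{R^s}R(1)$. For a word $\mathbf u$ in simple reflections, let $B_{\mathbf u}$ be the corresponding tensor product. We often omit $\otimes$. The **Ext-enhanced category** $\mathcal E$ is the supermonoidal category with objects $B_{\mathbf u}$ and morphisms $\operatorname{Ext}=\operatorname{Ext}^\bullet_{R\otimes R}$. For example, $\operatorname{Ext}(R,R)=R\otimes\Lambda[\theta_1,\dots,\theta_r]$.

We use three degrees $(a,p,t)$, together with a parity that governs signs:

- A class in $\operatorname{Ext}^a$ of internal degree $n$ has degree $(a,n+2a,0)$ and parity $a$.
- We have $\deg x_i=(0,2,0)$ and $\deg y_i=(0,0,2)$.
- Differentials of complexes are odd of degree $(0,1,1)$.

For an ordinary complex of Soergel bimodules, $t$ is the cohomological degree and $p=n+2a+t$. The shift $\{1\}$ raises $t$ by one and fixes $p$.

### What was known

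*Freeness.* The groups $\operatorname{Ext}(B,B')$ were known to be free in type A (Rasmussen [Ra]), for Weyl groups by means of character sheaves (Webster–Williamson [WW]), and for dihedral groups (Li [Li]). Li also presents $\mathcal E$ by generators and relations in rank two.

*Koszul duality.* In Ext degree zero, this is due to Bezrukavnikov–Yun [BY], Achar–Makisumi–Riche–Williamson [AMRW] and Riche–Vay [RV]. Hogancamp and Makisumi [HM] proposed an extension to $\mathcal E$; the conjecture is stated in [Li, §1.2]. They constructed the functor for $GL_2$, assuming an exchange law for convolution.

*Mirror symmetry.* The uncolored symmetry in type A is due to Oblomkov–Rozansky [OR] and Gorsky–Hogancamp–Mellit [GHM]. Gukov and Stošić [GS] conjectured a colored version that transposes Young diagrams. Conners [C] formulated it for y-ified homology and proved it for positive torus links with one component colored by a row or column.

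### New results

For a Soergel bimodule $B$, put $B^!=\operatorname{Hom}(R,B)$ and $B^*=B/(x-x')B$. For a root $\alpha$, let $\theta_\alpha$ be the corresponding linear combination of the $\theta_i$. A subscript $(\alpha)$ denotes localization at the prime $(\alpha)\subset R$.

**Theorem A.** *For Soergel bimodules $B,B'$, the group $\operatorname{Ext}^a(B,B')$ is free as a left and as a right $R$-module. The map $B\to B^*$ induces an isomorphism*
$$\operatorname{Ext}^a(R,B)\cong\{\omega\in B^*\otimes\Lambda^a[\theta]:\ \theta_\alpha\wedge\omega\in B^!_{(\alpha)}\otimes\Lambda^{a+1}[\theta]\text{ for all roots }\alpha\}.$$

By adjunction, this describes all morphism spaces of $\mathcal E$.

In §4 we construct the monoidal category $\mathsf{FM}$ of Ext-enhanced free-monodromic complexes and its tilting objects $T_s$. Convolution is defined as a derived tensor product, so no exchange law has to be assumed.

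**Theorem B (Ext-enhanced Koszul duality).** *There is a fully faithful monoidal functor $\Phi:\mathcal E\to\mathsf{FM}$ with $\Phi(B_s)=T_s$. It preserves $a$ and exchanges $p$ with $t$. It induces a triangulated equivalence*
$$K^b(\mathcal E\otimes_Rk)\simeq K^b(k\otimes_R\mathcal E)$$
*with the same effect on degrees, taking Bott–Samelson objects to tilting objects.*

Here direct sums and shifts are adjoined before forming $K^b$.

For a word $\beta$ in the braid group of $W$, let $HY(\beta)$ be its y-ified triply graded homology [GH], recalled in §6. Let $w\in W$ be the image of $\beta$, and put $c=\operatorname{codim}V^w$. If $V^w=0$, then $HY(\beta)$ is the ordinary triply graded homology.

**Theorem C (mirror symmetry).** *For every finite $W$ and every $\beta$ there is an isomorphism*
$$\mu_\beta:HY(\beta)_{a,p,t}\xrightarrow{\ \sim\ }HY(\beta)_{a,\,t-c,\,p+c}$$
*with $\mu_\beta y_i=x_i\mu_\beta$ and $\mu_\beta x_i=-y_i\mu_\beta$.*

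In type A, inserting infinite full twists gives a homology $HY_\lambda(\beta)$ for each tuple $\lambda$ of Young diagrams (§7). Write $\lambda^{\mathsf T}$ for the tuple of transposes.

**Theorem D (colored mirror symmetry).** *We have*
$$HY_\lambda(\beta)_{a,p,t}\cong HY_{\lambda^{\mathsf T}}(\beta)_{a,\,t-c,\,p+c}.$$
*For rows and columns, $HY_\lambda$ is the homology defined by the y-ified row projector of [BGHW] and column projector of [C]. Hence row–column mirror symmetry holds for every link, with any row or column on each component.*

For other diagrams we do not compare $HY_\lambda$ with the Elias–Hogancamp projectors.

The proof has two ingredients. A transfer argument (§2) controls all higher Ext groups by ordinary Hom spaces. A differential on $\mathcal E$ (§3) then produces the duality functor, with no need for a presentation of $\mathcal E$.

## 2. Transfer and freeness

Let $x_s$ be the coordinate along a unit root of $s$. Let $m:B_s\to R$ be multiplication, and let $\iota:R\to B_s$ send $1$ to $x_s+x_s'$. Both composites equal $x_s+x_s'$. The Rouquier complexes are
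$$F_s=[B_s\xrightarrow{m}R(1)],\qquad E_s=[R(-1)\xrightarrow{\iota}B_s],$$
with $B_s$ in cohomological degree zero. Let $F_w,E_w$ be their products along a chosen reduced word for $w$.

We use the following published results.

**(S)** [So] The indecomposable bimodule $B_w$ is a summand of $B_{\mathbf u}$ for any reduced word $\mathbf u$ of $w$. If $\mathbf u$ is any word of length $\ell$, then $B_{\mathbf u}$ is a sum of shifts of $B_v$ with $\ell(v)\le\ell$. The bimodule $B_{w_0}$ is a shift of $R\otimes_{R^W}R$.

**(R)** [Ro], [LW] Up to homotopy, the $F_s$ satisfy the braid relations and $E_s=F_s^{-1}$. The complex $\operatorname{Hom}^\bullet(F_w,E_v)$ is acyclic if $w\ne v$. If $w=v$, its cohomology is a free right $R$-module on one generator of cohomological and internal degree zero.

We also use some elementary facts. Soergel bimodules are free on each side, $R^W$ acts centrally on them, and $B_s$ is self-dual. If $Q=\operatorname{Frac}R$, then $B\otimes_RQ$ is a sum of twisted bimodules $Q_w$, which are simple and pairwise non-isomorphic. Moreover $F_w\otimes_RQ\simeq Q_w\simeq E_w\otimes_RQ$.

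**Lemma 2.1.** *For a Soergel bimodule $B$, the cohomology of $\operatorname{Hom}^\bullet(F_w,BE_v)$ lies in cohomological degree zero and is a free right $R$-module.*

*Proof.* It suffices to treat $B=B_{\mathbf u}$. Induct on the length of $\mathbf u$, starting from (R). Write $B=B'B_s$. If $sv>v$, use the triangle
$$B'E_v(-1)\to BE_v\to B'E_{sv}.$$
If $sv<v$, then $F_sE_v\simeq E_{sv}$, and we use $B'E_{sv}\to BE_v\to B'E_v(1)$. ∎

Put $G_w(B)=H^0\operatorname{Hom}^\bullet(F_w,BE_w)$.

**Proposition 2.2 (transfer).** *Regard $B\mapsto\operatorname{Ext}^a(R,B)$ as a functor to $R^W$-modules graded by $p$. It is a direct summand of a functor with a finite filtration whose subquotients are finite direct sums of the functors $G_w$, without shifts.*

The cellular filtration below is the one used to compute traces of the Soergel category in [EL], [GHW]. For Weyl groups, the statement is suggested by the Springer-theoretic descriptions of Hochschild homology in [BT], [Tr].

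*Proof.* Let $P$ be the sum of the $B_{\mathbf u}$ over the chosen reduced words. Put $A=\operatorname{End}(P)$, with maps of all degrees. Right multiplication makes $R$ central in $A$. Define an $A$-bimodule
$$M_B=\operatorname{Hom}(P,BP),\qquad f\cdot\varphi\cdot g=(1_B\otimes f)\,\varphi\,g.$$
We compare the Hochschild homology $HH_j(A;M_B)$ with $HH_j(R;B)$.

*Step 1: a filtration of $A$.* Let $I_\ell\subset A$ be the ideal spanned by maps factoring through some $B_{\mathbf u}$ of length at most $\ell$. Put
$$L_w=H^0\operatorname{Hom}^\bullet(F_w,P),\qquad N_w=H^0\operatorname{Hom}^\bullet(P,E_w).$$
By Lemma 2.1 and adjunction, these modules are free over $R$, and the two Hom complexes are projective resolutions of them over $A$.

The terms $F_w^1$ and $E_w^{-1}$ involve only words of length $\ell(w)-1$. So composition defines a bimodule map
$$\bigoplus_{\ell(w)=\ell}L_w\otimes_RN_w\longrightarrow I_\ell/I_{\ell-1},\tag{1}$$
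which is surjective by (S).

Let $n_w$ be the multiplicity of $Q_w$ in $P\otimes_RQ$. Both $L_w$ and $N_w$ have rank $n_w$, and $A\otimes_RQ=\prod_w\operatorname{Mat}_{n_w}(Q)$. Summing over $\ell$, the sources and targets of (1) have equal total rank. The sources are free, so every map (1) is an isomorphism.

*Step 2: the induced filtration.* To resolve the $A$-bimodule $L_w\otimes_RN_w$, tensor the two resolutions over $k$. Then take the Koszul complex of the differences of the two central $R$-actions.

For Soergel bimodules $X,Y$ we have
$$\operatorname{Hom}(P,Y)\otimes_AM_B\otimes_A\operatorname{Hom}(X,P)=\operatorname{Hom}(X,BY).$$
The two $R$-actions agree on this space, so the Koszul differential becomes zero. Lemma 2.1 therefore gives
$$\operatorname{Tor}^{A^e}_j(L_w\otimes_RN_w,M_B)=G_w(B)\otimes\Lambda^jV,\tag{2}$$
with $\Lambda^jV$ in internal degree $2j$.

The inclusion $I_{\ell-1}\subset I_\ell$ splits over $Q$, because $A\otimes_RQ$ is semisimple. So the connecting maps of the long exact Tor sequence have $R$-torsion image. By induction on $\ell$ their targets are free, and hence they vanish. Thus $HH_j(A;M_B)$ has a filtration with subquotients (2), natural in $B$.

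*Step 3: splitting.* Let $e\in A$ project onto a summand $B_{w_0}$ of $P$. Choose a homogeneous left basis of $P$ consisting of a basis of $\ker e$ and the elements $1\otimes h$, where $h$ runs over a basis of $R$ over $R^W$. Forgetting the right action gives maps
$$A\to\operatorname{Mat}_n(R),\qquad M_B\to\operatorname{Mat}_n(B^{\rm op}).$$
Here $B^{\rm op}$ is $B$ with its two actions exchanged. The matrix of $e$ is a diagonal idempotent of rank $|W|$.

For $f\in R$, the matrix $fe$ lies in $A$. For $b\in B$, the matrix $be$ lies in $M_B$: it is the map $g\otimes h\mapsto gb\otimes(1\otimes h)$, which is well defined because $R^W$ is central on $B$. We obtain maps of unnormalized Hochschild complexes
$$C_\bullet(R;B^{\rm op})\to C_\bullet(A;M_B)\to C_\bullet(\operatorname{Mat}_nR;\operatorname{Mat}_nB^{\rm op})\xrightarrow{\rm tr}C_\bullet(R;B^{\rm op}).$$
The last map is the generalized trace
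$$\varphi\otimes f_1\otimes\dots\otimes f_j\mapsto\sum\varphi_{i_0i_1}\otimes(f_1)_{i_1i_2}\otimes\dots\otimes(f_j)_{i_ji_0}.$$
The composite is multiplication by $|W|$. All the maps preserve degree and are natural in $B$, hence $R^W$-linear.

Finally, the Koszul complex identifies $\operatorname{Ext}^a(R,B)$ with $HH_{r-a}(R;B^{\rm op})(2r)$. An element of $G_w(B)$ of degree $n$ therefore contributes in $p$-degree $n+2(r-a)-2r+2a=n$. ∎

**Proof of Theorem A.** By Lemma 2.1 and Proposition 2.2, $\operatorname{Ext}^a(R,B)$ is free over $R^W$. So it is a maximal Cohen–Macaulay graded $R$-module, and is free over $R$. The adjunctions
$$\operatorname{Ext}(R,B^\vee B')\cong\operatorname{Ext}(B,B')\cong\operatorname{Ext}(R,B'B^\vee)$$
give right and left freeness in general.

The group $\operatorname{Ext}(R,B)$ is the cohomology of $B\otimes\Lambda[\theta]$ with differential $\sum(x_i-x_i')\theta_i$. Its map to $B^*\otimes\Lambda[\theta]$ is an isomorphism over $Q$. Both modules are free, since $B^*$ is a shift of $\operatorname{Ext}^r(R,B)$. So the map is injective, and its image is determined by its localizations at the height one primes $\mathfrak q$ of $R$.

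Embed $B$ in a finite sum of twisted bimodules $R_w$ and localize at $(\mathfrak q,x-x')$. Only those $w$ that fix the hypersurface of $\mathfrak q$ pointwise survive. If $\mathfrak q$ is not generated by a root, then only $w=1$ survives and the map is an isomorphism.

If $\mathfrak q=(\alpha)$, take $x_1$ along $\alpha$. Only $1$ and $s_\alpha$ survive, so $x_i-x_i'$ acts as zero for $i\ge2$. Hence
$$\operatorname{Ext}(R,B)_{(\alpha)}=\big(B^!_{(\alpha)}\oplus B^*_{(\alpha)}\theta_1\big)\otimes\Lambda[\theta_2,\dots,\theta_r].$$
This is the stated condition. ∎

**Remark.** Theorem A fails for infinite groups; compare [Pa]. Take the geometric representation of the universal Coxeter group on $s,t,u$, and let $B=B_{(s,t,u,s,t,u)}$. Four subexpressions have product $1$, so $B^*$ has rank four. The left module $B\otimes_Rk$ has Betti numbers $1,6,15,\dots$ and is killed by the invariant quadratic form. If it had four generators, the third number would be at most $5+3\cdot3=14$. So $\operatorname{Ext}^3(R,B)\cong B^*$ is not free.

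## 3. A differential on $\mathcal E$

The following is a monoidal form of Rasmussen's $\mathfrak{sl}_1$ differential [Ra].

The element $q=\frac12\sum(x_i^2-x_i'^2)$ kills every $X\in\mathcal E$. On a free resolution of $X$, choose a homogeneous null-homotopy $h_X$ of $q$. For $f\in\operatorname{Ext}^a(X,Y)$, put
$$\partial f=h_Yf-(-1)^afh_X.$$
Since $q$ is central, this defines an odd operator on Ext of degree $(-1,2,0)$.

Two choices of $h_X$ differ by a cycle of cohomological degree $-1$, and $h_X^2$ is a cycle of degree $-2$. Negative Ext groups vanish, so $\partial$ is independent of the choices and $\partial^2=0$. It is a derivation for composition. Taking $h_{XY}=h_X\otimes1+1\otimes h_Y$ shows that it is also a derivation for tensor product.

Put $\epsilon(R)=k$, and put $\epsilon(B_{\mathbf u})=0$ for nonempty $\mathbf u$. On $\operatorname{Ext}(R,R)$, let $\epsilon$ be the augmentation.

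**Lemma 3.1.** *This defines a monoidal functor $\epsilon$ from $\mathcal E$ to vector spaces, and each map*
$$\epsilon:(\operatorname{Ext}(X,Y),\partial)\to(\operatorname{Hom}(\epsilon X,\epsilon Y),0)$$
*is a quasi-isomorphism.*

*Proof.* On the Koszul resolution of $R$, with generators $e_i$, take $h=\frac12\sum(x_i+x_i')e_i$. Then $\partial\theta_i=x_i$, so $\operatorname{Ext}(R,R)$ has $\partial$-homology $k$.

Up to shift, $B_s$ is the quotient of $R\otimes R$ by the regular sequence $q,\ x_2-x_2',\dots,x_r-x_r'$, where $x_1=x_s$. On its Koszul resolution take $h=e_1$. Contraction with the dual of $e_1$ gives a class $\phi$ with $\partial\phi=\mathrm{id}_{B_s}$.

Hence the identity of every nonempty word is a boundary. All complexes $\operatorname{Ext}(X,Y)$ involving a nonempty word are therefore acyclic. Moreover, an Ext degree zero endomorphism of $R$ that factors through a nonempty word is a boundary, so $\epsilon$ kills it. Thus $\epsilon$ is a functor, and it is clearly monoidal. ∎

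## 4. Free-monodromic complexes

### The category

Consider finite formal sums $X=\bigoplus B_{\mathbf u}\boxtimes M_{\mathbf u}$. Each *coefficient* $M_{\mathbf u}$ is a triply graded $S$-superbimodule, bounded below in $t$ and free on each side. Morphisms are matrices with entries in
$$\operatorname{Ext}(B_{\mathbf u},B_{\mathbf v})\otimes_k\operatorname{Hom}_{S\otimes S}(M_{\mathbf u},N_{\mathbf v}).$$
A *curved complex* is such an $X$ with an odd endomorphism $\delta$ of degree $(0,1,1)$ satisfying
$$\delta^2=\langle x,y\rangle-\langle x',y'\rangle.$$

Curved complexes form a dg category $\mathcal C$ with differential $[\delta,-]$. The curvatures telescope under tensor product over $R$ and $S$. So $\mathcal C$ is monoidal, with unit $\mathbf 1=R\boxtimes S$.

Call a short sequence of closed degree zero morphisms *exact* if it has the form $\bigoplus\mathrm{id}\boxtimes(\text{a short exact sequence of coefficients})$. Define $\mathsf{FM}$ as the quotient of the homotopy category of $\mathcal C$ by the thick subcategory generated by totalizations of exact sequences. This is an absolute derived category in the sense of [Po]. Tensor product preserves exact sequences, so $\mathsf{FM}$ is monoidal.

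To compute morphisms, put
$$K=R\boxtimes(S\otimes\Lambda[\eta_1,\dots,\eta_r]\otimes S),\qquad\delta_K=\sum_i\big((y_i-y_i')\partial_{\eta_i}+x_i\eta_i\big),$$
with $\deg\eta_i=(0,-1,1)$.

The augmentation $K\to\mathbf 1$ is invertible in $\mathsf{FM}$. Indeed, the canonical truncations of the Koszul resolution of $S$ are stable under the $\eta_i$, and they filter the kernel. Each subquotient has two terms joined by an isomorphism, whose inverse is a contracting homotopy.

The coefficients of $KX$ are free bimodules, so $\operatorname{Hom}_{\mathcal C}(KX,-)$ is exact. Therefore $\operatorname{Hom}_{\mathsf{FM}}(X,Y)$ is the cohomology of
$$C(X,Y):=\operatorname{Hom}_{\mathcal C}(KX,Y)=\Lambda[\xi]\otimes\operatorname{Hom}'(X,Y),$$
with differential
$$d=[\delta,-]+\sum_i\big(\xi_i[y_i,-]-x_i\partial_{\xi_i}\big).\tag{3}$$
Here $\deg\xi_i=(0,1,-1)$, and $\operatorname{Hom}'$ uses maps of coefficients that are only right $S$-linear.

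The closed map $K\to KK$ given by $\eta_i\mapsto\eta_i\otimes1+1\otimes\eta_i$ shows that composition is the evident product on $\Lambda[\xi]\otimes\operatorname{Hom}'$. For coefficients of finite rank, and up to sign conventions, these are the morphism complexes of [HM, §4] for the objects $(X,\delta+\sum\xi_iy_i)$.

### Tilting objects

Let $\check B_s$ be the copy of $B_s$ over $S$. Put $S^+=S$, and let $S^-$ be $S$ with right action twisted by $s$. Let $m^\pm:\check B_s\to S^\pm$ be the quotient maps, and let $\iota^\pm:S^\pm\to\check B_s$ send $1$ to $y_s\pm y_s'$.

These maps have $t$-degree one. Both composites of $m^\pm$ and $\iota^\pm$ equal $y_s\pm y_s'$. The sequences $0\to S^\mp\to\check B_s\to S^\pm\to0$ are exact.

Define
$$T_s=(R\boxtimes\check B_s)\oplus(B_s\boxtimes S^-),\qquad\delta=\iota\boxtimes m^-+\tfrac12\,m\boxtimes\iota^-,$$
with the second summand odd. Then $\delta^2=\frac12(x_s+x_s')(y_s-y_s')$. This is the required curvature, because $(x_s-x_s')(y_s+y_s')$ vanishes on both summands. In a right basis of $\check B_s$, the object $T_s$ is the usual three-term free-monodromic tilting complex. Write $T_{\mathbf u}$ for products.

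The y-ified Rouquier complexes are, up to parity,
$$F_s^y=\big((B_s\oplus R\{1\})\boxtimes S^-,\ m+y_s\iota\big),\qquad E_s^y=\big((R\{-1\}\oplus B_s)\boxtimes S^-,\ \iota+y_sm\big).$$
The two exact sequences for $\check B_s$ give exact sequences
$$0\to\mathbf 1\{1\}\xrightarrow{\iota^+}T_s\to E^y_s\to0,\qquad0\to F_s^y\to T_s\xrightarrow{m^+}\mathbf 1\{-1\}\to0.\tag{4}$$

The object $T_s$ is self-dual in $\mathcal C$. Its two summands are self-dual with evaluations of degree zero, and the signed mate of $\delta$ makes the dual a curved complex. The two components of this mate lie in the same one-dimensional spaces as those of $\delta$. Their product is fixed by the curvature, so rescaling one summand identifies the dual with $T_s$.

## 5. Koszul duality

**Proposition 5.1.** *The space $\operatorname{Hom}_{\mathsf{FM}}(T_{\mathbf u},T_{\mathbf v})$ is concentrated in $p=0$.*

*Proof.* By self-duality it suffices to treat $C(\mathbf 1,T_{\mathbf u})$. This complex is free over $k[y']$ and bounded below in $t$. Filtering by powers of $(y')$ reduces the claim to its quotient by $(y')$.

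For any of the objects $Y$ under consideration, put
$$\overline Y=\Big(\Lambda[\xi]\otimes Y/(y'),\ \ \delta+\sum_i(\xi_iy_i-x_i\partial_{\xi_i})\Big).$$
This is an ordinary bounded complex of Soergel bimodules. The quotient in question is $\operatorname{Ext}(R,\overline{T_{\mathbf u}})$, with Ext applied termwise.

By Proposition 2.2, it suffices to show that each complex $G_w(\overline{T_{\mathbf u}})$ has cohomology only in $p=0$. By Lemma 2.1, this is the case $v=w$ of the following claim:

$$\operatorname{Hom}^\bullet(F_w,\overline{T_{\mathbf u}}E_v)\text{ has cohomology only in }p=0,\text{ for all }v,w\in W.$$

For the empty word, this is the Koszul complex of the left action of $x$ on $\operatorname{Hom}^\bullet(F_w,E_v)$. By (R), it is acyclic unless $v=w$. If $v=w$, the left action on the rank one cohomology module is the right action twisted by $w$, as one sees over $Q$. So the Koszul cohomology is $k$ in degree zero.

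For the inductive step, note that $Y\mapsto\overline Y$ takes exact sequences to termwise split ones. Also $\overline{YF_s^y}\cong\overline YF_s$ and $\overline{YE_s^y}\cong\overline YE_s$. Put $Y=T_{\mathbf u}$. Then (4) gives triangles
$$\overline YE_v\{1\}\to\overline{YT_s}E_v\to\overline YE_{sv}\qquad(sv>v),$$
$$\overline YE_{sv}\to\overline{YT_s}E_v\to\overline YE_v\{-1\}\qquad(sv<v).$$
The shifts do not change $p$, so the claim follows. ∎

**Proof of Theorem B.** The operator $\partial$ and the functor $\epsilon$ extend by acting on the $\mathcal E$ factor. The functor $\epsilon$ kills the curvature and so produces complexes of $S$-bimodules. We have $\epsilon T_{\mathbf u}=\check B_{\mathbf u}$, and $\epsilon K$ is the Koszul resolution of $S$.

Put $C=C(T_{\mathbf u},T_{\mathbf v})$. The differentials of these objects have Ext degree zero, so $\partial$ anticommutes with $d$. Thus $D=d+\partial$ is a differential.

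Both $d$ and $\partial$ raise $a+p$ by one and lower $a-t$ by one. Since $a$ is bounded, each bidegree $(a+p,a-t)$ contains finitely many tridegrees. So both spectral sequences of this double complex converge.

Taking $\partial$ first, Lemma 3.1 shows that $\epsilon$ induces an isomorphism
$$H(C,D)\cong H\big(\operatorname{Hom}_{S\otimes S}(\epsilon K\otimes_S\check B_{\mathbf u},\check B_{\mathbf v})\big)=\operatorname{Ext}_{S\otimes S}(\check B_{\mathbf u},\check B_{\mathbf v}).$$

Taking $d$ first, we get $H(C,d)$, which lies in $p=0$ by Proposition 5.1. The later differentials have degrees $(-j,j+1,1-j)$ with $j\ge1$, so they vanish. Each bidegree contains only one tridegree with $p=0$, so $H(C,d)\cong H(C,D)$ canonically.

Explicitly, a $d$-cocycle $f_0$ of degree $(a,0,t)$ extends to a $D$-cocycle
$$f=f_0+f_1+\dots+f_a,\qquad\deg f_j=(a-j,\,j,\,t-j),$$
whose class depends only on $[f_0]$. We obtain an isomorphism
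$$\Psi:\operatorname{Hom}_{\mathsf{FM}}(T_{\mathbf u},T_{\mathbf v})\xrightarrow{\ \sim\ }\operatorname{Ext}_{S\otimes S}(\check B_{\mathbf u},\check B_{\mathbf v}),\qquad[f_0]\mapsto[\epsilon f].$$
The element $\epsilon f=\epsilon f_a$ has degree $a$ in the $\xi_i$. It represents a class in $\operatorname{Ext}^a$ of internal degree $t-2a$. After renaming $y$ as $x$, this class has degree $(a,t,0)$.

*Composition.* The operator $D$ is a derivation, leading terms multiply, and $\epsilon$ is a functor. So $\Psi$ respects composition. It also sends a closed morphism $g:T_{\mathbf u}\to T_{\mathbf v}$ of $\mathcal C$ with $a=p=0$ to $\epsilon g$.

*Tensor product.* Let $f:KX\to Y$ and $g:KX'\to Y'$ be $D$-cocycles as above. Choose a closed degree zero map $b:KXX'\to KXKX'$ that lifts the identity of $XX'$ up to homotopy. It has Ext degree zero, so $Db=0$.

Then $(f\otimes g)b$ is a $D$-cocycle whose leading term represents $[f_0]\otimes[g_0]$. Applying $\epsilon$ gives $(\epsilon f\otimes\epsilon g)\,\epsilon b$. Since $\epsilon b$ is a comparison map between free resolutions, this represents $\Psi[f_0]\otimes\Psi[g_0]$.

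So $\Phi=\Psi^{-1}$ is fully faithful and monoidal.

*The triangulated equivalence.* Let $\mathcal A$ be the dg category with morphism complexes $C(T_{\mathbf u},T_{\mathbf v})/(y')$. By Theorem A and $\Psi$, the cohomology of $C$ is free over $k[y']$. Thus $H(\mathcal A)\cong\mathcal E\otimes_Rk$, with $p$ and $t$ exchanged. This cohomology lies in $p=0$, so truncation in $p$ shows that $\mathcal A$ is formal.

Setting $x=y'=0$ turns $T_{\mathbf u}$ into the tilting complex $T^0_{\mathbf u}$ over $k\otimes_R\mathcal E$. Setting $x=\xi=0$ defines a dg functor from $\mathcal A$ to these complexes.

This functor is a quasi-isomorphism on morphisms. Indeed, filter by $t$ plus the number of $\xi$'s. The leading part of (3) is then the Koszul differential of $x$, acting on a module that is free by Theorem A.

Finally, $T^0_{\mathbf u}$ contains $B_{\mathbf u}$ once, and all its other terms are shorter words. So the $T^0_{\mathbf u}$ generate $K^b(k\otimes_R\mathcal E)$ under shifts and cones. Passing to twisted complexes gives the equivalence. ∎

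## 6. Mirror symmetry

For a braid word $\beta$ with image $w$, let $F_\beta$ be its Rouquier complex. Let $F^y_\beta$ be the corresponding product of the $F_s^y$ and $E_s^y$. Its coefficients are shifts of $S$ twisted by $w$, on which the relations $y=y'$ cut out $V^w$. The space
$$CY(\beta)=\operatorname{Ext}(R,F_\beta)\otimes k[V^w]$$
inherits a differential from $F^y_\beta$. Its cohomology is $HY(\beta)$. If $\gamma$ is a pure braid, tensor product gives a map $HY(\beta)\otimes HY(\gamma)\to HY(\beta\gamma)$.

We prove Theorem C together with the identity
$$\mu_{\beta\gamma}(hg)=\pm\,\mu_\beta(h)\,\mu_\gamma(g)\qquad(\gamma\text{ pure}).\tag{5}$$
The sign depends only on the words and the degrees. The method is to compute the cohomology of one complex in two ways.

**The complex.** Adjoin a further copy $Z$ of $k[V^w]$, with tautological vector $z$ of degree $(0,2,0)$. Let $s_1,\dots,s_\ell$ be the reflections underlying the letters of $\beta$. Put $z^{(0)}=z$ and $z^{(j)}=s_jz^{(j-1)}$, so that $z^{(\ell)}=z$.

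For the $j$-th letter, write $s=s_j$ and let $\zeta$ be the coordinate of $z^{(j-1)}$ along the unit root of $s$. According to the sign of the letter, take
$$\widetilde F_s=(T_s\oplus\mathbf 1,\ \delta+m^+-\zeta\iota^+)\qquad\text{or}\qquad\widetilde E_s=(T_s\oplus\mathbf 1,\ \delta+\iota^+-\zeta m^+).$$
The summand $\mathbf 1$ is odd and is shifted to $p=1$ in the first case and $p=-1$ in the second.

Since $m^\pm\iota^\mp=0$, the new terms change the curvature by
$$-\zeta(y_s+y_s')=-\langle z^{(j-1)},y\rangle+\langle z^{(j)},y'\rangle.$$
So the product $\widetilde F_\beta$ has curvature $\langle x-z,y\rangle-\langle x'-z,y'\rangle$. For any $X$ with this curvature, define the complex
$$C_z(X)=\Lambda[\xi]\otimes\operatorname{Ext}(R,X),\qquad d=\delta+\sum_i\big(\xi_i(y_i-y_i')-(x_i-z_i)\partial_{\xi_i}\big).$$
The functor $C_z$ is exact and preserves contractibility.

**First computation.** By (4), there is an injection $F_s^y\otimes Z\to\widetilde F_s$ and a surjection $\widetilde E_s\to E_s^y\otimes Z$. The cokernel and kernel each consist of two copies of $\mathbf 1$ joined by the identity, so they are contractible. Tensoring these maps gives a zigzag of quasi-isomorphisms between $C_z(\widetilde F_\beta)$ and $C_z(F^y_\beta\otimes Z)$.

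Choose coordinates in which $V^w$ is cut out by the first $c$ of them. Then $z_i=0$ for $i\le c$. On $F_\beta^y$, the elements $y_i-y_i'$ vanish for $i>c$ and form a regular sequence for $i\le c$. Define
$$\rho:C_z(F^y_\beta\otimes Z)\to CY(\beta)$$
by setting $y=y'$, setting $z_i=x_i$ for $i>c$, and taking the coefficient of the monomial $\xi_1\cdots\xi_c$. This is a chain map of degree $(0,-c,c)$.

Filter by $p-\#\{\xi_i:i\le c\}+\#\{\xi_i:i>c\}$. The leading differential is
$$\sum_{i\le c}\xi_i(y_i-y_i')-\sum_{i>c}(x_i-z_i)\partial_{\xi_i}.$$
This is the Koszul differential of a regular sequence, and $\rho$ is its augmentation. So $\rho$ is a quasi-isomorphism, and
$$HY(\beta)_{a,p,t}\cong H(C_z(\widetilde F_\beta))_{a,\,p+c,\,t-c}.\tag{6}$$

**Second computation.** The object $\widetilde F_\beta$ is a cube whose vertices are $p$-shifts of $T_{\mathbf u}\otimes Z$, for subwords $\mathbf u$. Let $\nu$ be the shift of the vertex plus the $p$-degree in $Z$.

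Write $d=d_0+d_1+d_2$, where $d_j$ raises $\nu$ by $j$:

- $d_0$ is the differential of $\bigoplus C(\mathbf 1,T_{\mathbf u})\otimes Z$;
- $d_1$ consists of the terms involving $m^+$ and $\iota^+$;
- $d_2=\sum z_i\partial_{\xi_i}$.

The filtration by $\nu$ is finite in each tridegree. The map $\Psi$ identifies the first page of its spectral sequence with
$$\bigoplus\operatorname{Ext}_{S\otimes S}(S,\check B_{\mathbf u})\otimes Z,$$
with differential $\epsilon d_1$. The differential of each crossing is $m^+-\zeta\iota^+$ or $\iota^+-\zeta m^+$. So this page is $CY(\beta)$, written in the variables $(y,-z)$ in place of $(x,y)$, with $p$ and $t$ exchanged.

By Proposition 5.1, the first page is concentrated in $p=\nu$. Every differential raises $p$ by one, so all later differentials vanish. In each tridegree only one filtration step survives. Hence there is a canonical isomorphism
$$H(C_z(\widetilde F_\beta))_{a,p,t}\cong HY(\beta)_{a,t,p}.\tag{7}$$

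Define $\mu_\beta$ as the composite of (6) and (7). On $C_z$, multiplication by $\xi_i$ gives a homotopy between $x_i$ and $z_i$. So $\mu_\beta$ carries the actions of $(x,y)$ to those of $(-y,x)$. This proves Theorem C.

**Proof of (5).** Multiplication in $\Lambda[\xi]$ and tensor product define a chain map
$$C_z(\widetilde F_\beta)\otimes C_z(\widetilde F_\gamma)\to C_z(\widetilde F_{\beta\gamma}),$$
where the variable $z$ of $\gamma$ is restricted to $V^w$. The same formula applies along the zigzag of the first computation and commutes with its maps.

Since $\gamma$ is pure, a cocycle $g\in CY(\gamma)$ is itself a cocycle of $C_z(F_\gamma^y\otimes Z)$, involving neither $\xi$ nor $z$. We have $\rho(g)=g$ and $\rho(fg)=\rho(f)g$. So (6) is multiplicative.

The product also respects the filtration by $\nu$. On the first page, $\Psi$ turns it into the tensor product, because $\partial$ is a derivation for it and $\epsilon$ is monoidal. So (7) is multiplicative. The only signs come from the overall parity shifts of the crossings. ∎

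## 7. Colored homology

Let $W=S_N$ and $V=k^N$. Choose disjoint blocks of adjacent strands of sizes $n_1,\dots,n_m$. Let $\gamma$ be the product of the full twists $FT_{n_j}$ on these blocks. For a colored link, $\beta$ is a cabled braid with one block on each component.

Gorsky and Hogancamp [GH] prove that the $a=0$ part of $HY(FT_n)$ is isomorphic to the ideal $J_n\subset k[x,y]$ generated by the diagonally alternating polynomials. By the Künneth formula, the $a=0$ part of $HY(\gamma)$ is the product $J$ of the ideals of the blocks.

For a Young diagram $\kappa$ with $n$ boxes, let
$$\Delta_\kappa=\det\big(x_l^{\,i}y_l^{\,j}\big)_{1\le l\le n,\ (i,j)\in\kappa}\in J_n$$
be its Haiman determinant, with rows $i$ and columns $j$ numbered from zero. A single row gives the Vandermonde determinant in $y$, and a single column gives the one in $x$.

For $\lambda=(\lambda_1,\dots,\lambda_m)$ with $|\lambda_j|=n_j$, put $\Delta_\lambda=\prod\Delta_{\lambda_j}\in J$. Define
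$$HY_\lambda(\beta)=\operatorname{colim}\Big(HY(\beta)\xrightarrow{\Delta_\lambda}HY(\beta\gamma)\xrightarrow{\Delta_\lambda}HY(\beta\gamma^2)\to\cdots\Big),$$
where the terms after the first are shifted so that the maps have degree zero.

**Proof of Theorem D.** Let $\sigma$ be the substitution $(x,y)\mapsto(-y,x)$. It preserves $J$ and sends $\Delta_\lambda$ to $\pm\Delta_{\lambda^{\mathsf T}}$.

By Theorem C, $\sigma^{-1}\mu_\gamma$ is a $k[x,y]$-linear automorphism of $J$. A polynomial ring is normal, so every automorphism of a nonzero ideal is a nonzero scalar. Hence $\mu_\gamma(\Delta_\lambda)$ is a nonzero multiple of $\Delta_{\lambda^{\mathsf T}}$.

By (5), the maps $\mu_{\beta\gamma^j}$ intertwine the two directed systems up to nonzero scalars in each degree. The number $c$ does not depend on $j$. Taking colimits gives the asserted isomorphism.

It remains to identify the row and column theories. The blocks can be treated one at a time. Write $FT=FT_n$ for the twist on one block.

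*Rows.* The y-ified row projector of [BGHW, §5] is the homotopy colimit of the powers of the y-ified full twist along a nonzero class of degree $(0,0,n(n-1))$. In that degree, $J_n$ is spanned by $\Delta_{(n)}$. Homology commutes with the mapping telescope, so the two definitions agree.

*Columns.* Column-colored homology [C] is obtained by inserting the dual $\mathbf P$ of the y-ified Abel–Hogancamp projector. Modulo $y$, this is the dual of a resolution of $R$ by sums of shifts of $B_{w_0}$ [AH], where $w_0$ is the longest element of the block. So $\mathbf P$ is bounded below, and its unit $u:\mathbf 1\to\mathbf P$ is a quasi-isomorphism modulo $y$.

The map $g=\Delta_{(1^n)}:\mathbf 1\to FT$ has $t$-degree zero and is also a quasi-isomorphism modulo $y$. Indeed, the cohomology of the ordinary full twist is $R(-n(n-1))$ in cohomological degree zero, and $g$ is a nonzero element of its lowest degree.

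Work modulo $y$. An acyclic complex $X$ of Soergel bimodules for the block is contractible as a complex of left, or of right, $R$-modules. Hence $XB_{w_0}$ and $B_{w_0}X$ are contractible. In particular, $\mathbf P\otimes\operatorname{Cone}(g)$ is contractible.

The minimal complex of the half twist lies in degrees $\ge0$, and its degree zero term is $B_{w_0}$ [EW, Theorem 6.9]. So tensoring an acyclic bounded below complex with the half twist raises its lower bound by one, up to homotopy. The lower bound of $\operatorname{Cone}(u)\otimes FT^j$ therefore tends to infinity with $j$.

Now restore $y$ by filtering by its powers. This filtration is finite in each degree because the complexes are bounded below. The two vanishing statements give
$$\operatorname*{colim}_jHY(\beta\,FT^j)\ \cong\ \operatorname*{colim}_jHY(\beta\,\mathbf P\,FT^j)\ \cong\ HY(\beta\,\mathbf P).$$
The right side is column-colored homology. ∎
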